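\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{thmd}{Theorem D}
\newtheorem*{thme}{Theorem E}
\newtheorem*{quest}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}
\title[Conductance of a Galton--Watson tree]
{The distribution of the conductance\\ of a Galton--Watson tree}
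\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lyons, Pemantle and Peres asked whether the effective conductance of an infinite Galton--Watson tree has an absolutely continuous distribution. We prove that it does, for every nondeterministic offspring distribution and every bias in the transient range. When the offspring distribution has finite moments, we also find the critical order of smoothness of the density. Absolute continuity extends to general concave recursions on trees.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $(p_k)_{k\ge0}$ be a probability vector which is not concentrated at a single $k$ and whose mean $m=\sum kp_k$ belongs to $(1,\infty]$. Consider the Galton--Watson tree in which a vertex has $k$ children with probability $p_k$, and attach to its root one extra vertex, which serves as its parent. Write $f(s)=\sum p_ks^k$, and let $q<1$ be the probability that the tree is finite.

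For $\lambda>0$, the \emph{$\lambda$-biased random walk} moves from a vertex with $k$ children to its parent with probability $\lambda/(\lambda+k)$ and to each child with probability $1/(\lambda+k)$. For $\lambda=1$ this is the simple random walk. Given the tree, let $\beta$ be the probability that the walk started at the root never visits the extra vertex. If $\beta_1,\dots,\beta_k$ are the same quantities for the subtrees of the children of the root, then
\begin{equation}\label{rec}
\beta=\frac{\cC}{\lambda+\cC},\qquad \cC=\beta_1+\dots+\beta_k.
\end{equation}
Here $\cC$ is the effective conductance from the root to infinity, when the edges between generations $n$ and $n+1$ have conductance $\lambda^{-n}$. On a finite tree $\beta=0$. For infinite trees there is the following theorem of Lyons \cite{L90}.

\begin{thma}
If $0<\lambda<m$, then $\beta>0$ almost surely on the event that the tree is infinite.
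\end{thma}

From now on $0<\lambda<m$, and $\mu_\lambda$ denotes the law of $\beta$ conditioned on this event. The dimension of harmonic measure for the simple random walk \cite{LPP95} and the speed of the biased walk \cite{Aid} are expressed through this law, but no formula for the law itself is known. Lyons, Pemantle and Peres computed $\mu_1$ numerically from \eqref{rec}, and they included the following problem in their list \cite{LPP97} (see also Chapter~17 of \cite{LP}).

\begin{quest}
Is $\mu_1$, or equivalently the conditional law of $\cC$, absolutely continuous with respect to the Lebesgue measure?
\end{quest}

The difficulty is that the only source of randomness is discrete, while the recursion is nonlinear. In the continuous analogue studied by Curien and Le Gall \cite{CL}, a density is supplied by a uniformly distributed edge length. For linear recursions on trees, the Fourier transform satisfies a functional equation, from which one can extract its decay (see, e.g., \cite{Liu}). Neither device is available for \eqref{rec}.

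As a simpler model, Lyons \cite{L00} considered a random continued fraction without branching and proved that its law is singular for a range of parameters. Simon, Solomyak and Urba\'nski \cite{SSU} proved that it is absolutely continuous for almost every parameter in another range. More recently, Li \cite{Li} obtained power decay of the Fourier transform for stationary measures of random M\"obius maps. This applies to $\mu_\lambda$ when $m<\infty$, but decay with an unspecified small exponent does not by itself give a density. We know of no earlier answer to the Question for any offspring distribution. We answer it for all of them and for all biases.

\begin{thmb}
For every $0<\lambda<m$, the measure $\mu_\lambda$ is absolutely continuous with respect to the Lebesgue measure.
\end{thmb}

No moment assumption is made here. Moments enter when one asks how regular the density is. We regard the density as a function on $\R$ which vanishes outside $[0,1]$.

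\begin{thmc}
The density of $\mu_1$ is of class $C^\infty$ if and only if all moments of $(p_k)$ are finite.
\end{thmc}

For $\lambda\ne1$ there is one more obstruction to smoothness, created by long stretches of the tree without branching. Set
$$\kappa=\frac{\ln(1/f'(q))}{|\ln\lambda|},$$
with $\kappa=\infty$ if $\lambda=1$ or $f'(q)=0$. When $p_0=0$ we have $f'(q)=p_1$. For noninteger $r$, the symbol $C^r$ denotes the usual H\"older class.

\begin{thmd}
Assume that all moments of $(p_k)$ are finite, and let $r\ge0$. The density of $\mu_\lambda$ is of class $C^r$ if $r<\kappa-1$, and it is not of class $C^r$ if $r>\kappa-1$. If $\kappa<1$, then it is unbounded.
\end{thmd}

Theorem~B does not depend on the M\"obius form of \eqref{rec}. Let $(Z,\Phi)$ be a random pair, where $Z$ is a positive integer and $\Phi:[0,\infty)\to[0,1]$ is a concave $C^2$ function with $\Phi'>0$. We say that a probability measure $\mu$ on $(0,1]$ is \emph{invariant for $(Z,\Phi)$} if
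\begin{equation}\label{rde}
\Phi(X_1+\dots+X_Z)
\end{equation}
has law $\mu$ whenever the $X_i$ have law $\mu$ and are independent of each other and of $(Z,\Phi)$.

\begin{thme}
If $\PP(Z=1)<1$, then every measure invariant for $(Z,\Phi)$ is either a point mass or absolutely continuous.
\end{thme}

This covers also walks whose bias varies randomly from vertex to vertex, and the magnetization of the Ising model on a Galton--Watson tree.

The proof starts from an idea of Bergelson, Misiurewicz and Senti \cite[Lemma~3.1]{BMS}. They studied the semigroup generated by $x\mapsto ax$ and $x\mapsto bx+1$, where $a<1<b$. They observed that in the coordinate $\ln x$ neither generator expands, and that the additive constant forces a definite contraction as long as $x$ stays bounded. This holds along every sequence of maps, whatever its statistics. In \eqref{rde} the maps $\Phi$ may also expand, and the role of the additive constant is played by a side branch of the tree. The logarithmic metric lets us follow one path down to any prescribed scale with bounded distortion, and this keeps the Fourier transform away from $1$ at every high frequency. Branching then allows us to multiply many such bounds.

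Two further ideas are borrowed. Stopping times and Taylor expansion were used to produce sums of small independent variables by Kittle and Kogler \cite{KK}, in their work on self-similar measures. Our way of finding a binary subtree is that of Pakes and Dekking \cite{PD}.

Section~\ref{one} treats a single path, and Section~\ref{two} treats binary recursions with uniformly bounded derivatives. In Section~\ref{ac} we find such a recursion inside the general one and prove Theorems~E and~B. Theorems~C and~D are proved in Section~\ref{smooth}. For a finite measure $\rho$ on $\R$ we write
$$\widehat\rho(\xi)=\int e^{i\xi x}\,d\rho(x),\qquad
\|\rho\|_s^2=\int|\widehat\rho(\xi)|^2(1+\xi^2)^s\,d\xi,$$
so that $\|\cdot\|_s$ is the norm of the Sobolev space $H^s$.

\section{Concave maps in the logarithmic metric}\label{one}

In this section and the next one we fix constants $0<c<1\le B$ and set $I=[c,1]$. Let $\cT$ be the set of all concave $C^2$ maps $T:[0,1]\to I$ such that
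$$1/B\le T'\le B,\qquad |T''|\le B.$$
Let $\cG$ be the semigroup of all finite compositions of elements of $\cT$, including the identity. We regard its elements as maps of $I$, and for $g\in\cG$ we write $\ell(g)=\max_Ig'$. Set
$$\Delta=\exp(B^2/c^2),\qquad L=B\Delta.$$
The first lemma is our version of Lemma~3.1 of \cite{BMS}.

\begin{lemma}\label{contr}
If $g$ is a composition of $n$ elements of $\cT$, then
$$\ell(g)\le(1-c)^n/c\qquad\text{and}\qquad\min_Ig'\ge\ell(g)/\Delta.$$
\end{lemma}

\begin{proof}
In the coordinate $\ln x$, the derivative of $T\in\cT$ is $xT'(x)/T(x)$. By concavity, and since $T(0)\ge c$ and $T(x)\le1$,
$$xT'(x)\le T(x)-T(0)\le(1-c)T(x).$$
Hence $xg'(x)/g(x)\le(1-c)^n$. As $g(x)/x\le1/c$ on $I$, the first inequality follows.

Take $x,y\in I$, and let $x_j,y_j$ be their images under the $j$ innermost maps of the composition. By the first inequality, $|x_j-y_j|\le(1-c)^j/c$. For $T\in\cT$ the function $\ln T'$ is Lipschitz with constant $B^2$. Therefore
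$$|\ln g'(x)-\ln g'(y)|\le B^2\sum_{j\ge0}\frac{(1-c)^j}{c}=\ln\Delta.\qedhere$$
\end{proof}

We call a probability measure $\nu$ on $I$ \emph{stationary} if there is a random element $T$ of $\cT$ such that $\nu=\E\,T_*\nu$. Such a measure can be split into pieces of any prescribed size.

\begin{lemma}\label{stop}
Let $\nu$ be stationary, let $g\in\cG$ and let $0<h\le\ell(g)$. Then there is a random element $\tilde g$ of $\cG$ such that
$$g_*\nu=\E\,\tilde g_*\nu\qquad\text{and}\qquad h/L\le\ell(\tilde g)\le h.$$
\end{lemma}

\begin{proof}
Let $T_1,T_2,\dots$ be independent copies of $T$ and set $g_n=g\circ T_1\circ\dots\circ T_n$. By stationarity, the measures $(g_n)_*\nu$ form a martingale. Let $\tau$ be the first $n\ge0$ with $\ell(g_n)\le h$. By Lemma~\ref{contr} this stopping time is bounded, so $g_*\nu=\E\,(g_\tau)_*\nu$. If $\tau=0$, then $\ell(g_\tau)=h$. Otherwise
$$\ell(g_\tau)\ge\frac1B\min_Ig_{\tau-1}'\ge\frac{\ell(g_{\tau-1})}{L}>\frac hL.$$
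Thus we can take $\tilde g=g_\tau$.
\end{proof}

\begin{lemma}\label{gap}
Let $\nu$ be stationary and not a point mass. Then there is $\gamma\in(0,1)$ such that
$$|\widehat{g_*\nu}(\zeta)|\le\gamma\qquad\text{whenever $g\in\cG$ and $|\zeta|\,\ell(g)\ge1$.}$$
\end{lemma}

\begin{proof}
Apply Lemma~\ref{stop} with $h=1/|\zeta|$. By Lemma~\ref{contr}, for all $x,y\in I$ we have
$$\frac{|x-y|}{L\Delta}\le|\zeta|\,|\tilde g(x)-\tilde g(y)|\le1.$$
Since $\cos t\le1-t^2/4$ for $|t|\le1$, it follows that
\begin{align*}
|\widehat{\tilde g_*\nu}(\zeta)|^2
&=\iint\cos\bigl(\zeta(\tilde g(x)-\tilde g(y))\bigr)\,d\nu(x)\,d\nu(y)\\
&\le1-\frac1{4L^2\Delta^2}\iint(x-y)^2\,d\nu(x)\,d\nu(y).
\end{align*}
The last expression belongs to $(0,1)$ and does not depend on $g$, $\tilde g$ or $\zeta$. We call it $\gamma^2$, take square roots and average over $\tilde g$.
\end{proof}

One path alone does not produce a density.

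\begin{example}
Let $T(x)$ be $(x+1)/5$ or $(x+3)/5$ with equal probabilities. The stationary measure is nonatomic and is carried by a Cantor set of Lebesgue measure zero. Both maps extend to concave $C^2$ functions $[0,\infty)\to[0,1]$ with positive derivative, so Theorem~E fails for $Z\equiv1$.
\end{example}

\section{Two branches instead of one}\label{two}

Let $\cF$ be the set of all concave $C^2$ functions $F:[0,1]^2\to I$ such that
$$1/B\le\partial_iF\le B,\qquad|\partial_i\partial_jF|\le B\qquad(i,j=1,2).$$
If we iterate such functions $n$ times, we get $2^n$ independent variables, while the bounds on the derivatives deteriorate only exponentially in $n$. Each variable contributes one factor $\gamma$ from Lemma~\ref{gap}, so the gain is doubly exponential.

\begin{theorem}\label{decay}
Let $\nu$ be a probability measure on $I$ which is not a point mass. Assume that there is a random element $F$ of $\cF$ such that $F(X_1,X_2)$ has law $\nu$ whenever $X_1,X_2$ have law $\nu$ and $F,X_1,X_2$ are independent. Then there are constants $C,A$ such that
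$$|\widehat\nu(\xi)|\le\frac{C(\ln|\xi|)^A}{|\xi|}\qquad\text{for }|\xi|\ge2.$$
In particular $\|\nu\|_{1/4}<\infty$, and $\nu$ is absolutely continuous.
\end{theorem}

\begin{proof}
The map $x\mapsto F(x,X_2)$ is a random element of $\cT$. Hence $\nu$ is stationary, and Lemmas~\ref{stop} and~\ref{gap} apply.

Define random functions $F_n$ of $2^n$ variables by $F_0(x)=x$ and
$$F_n(\mathbf x,\mathbf y)=F\bigl(F^{(1)}_{n-1}(\mathbf x),F^{(2)}_{n-1}(\mathbf y)\bigr),$$
where $F^{(1)}_{n-1},F^{(2)}_{n-1}$ are copies of $F_{n-1}$, independent of each other and of $F$. The value of $F_n$ at independent variables of law $\nu$ has law $\nu$. The chain rule gives
\begin{equation}\label{der}
\partial_jF_n\ge B^{-n},\qquad\sum_j\partial_jF_n\le(2B)^n,\qquad
\sum_{i,j}|\partial_i\partial_jF_n|\le(8B^2)^n.
\end{equation}
The last bound follows by induction from
$$2B(8B^2)^{n-1}+4B(2B)^{2n-2}\le(8B^2)^n.$$

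Fix $\xi$ and $n$ such that $h=LB^n/|\xi|\le1$. Let $g_1,\dots,g_{2^n}$ be copies of the random map which Lemma~\ref{stop} assigns to the identity and to this $h$. Let $X_1,\dots,X_{2^n}$ have law $\nu$, and let all these objects and $F_n$ be independent. Then
$$X=F_n\bigl(g_1(X_1),\dots,g_{2^n}(X_{2^n})\bigr)$$
has law $\nu$.

Condition on $F_n$ and on all $g_j$. Set $a_j=g_j(c)$, $\mathbf a=(a_j)$ and $\zeta_j=\xi\,\partial_jF_n(\mathbf a)$. Since $|g_j(X_j)-a_j|\le h$, Taylor's formula and \eqref{der} give
$$\Bigl|\xi X-\xi F_n(\mathbf a)-\sum_j\zeta_j\bigl(g_j(X_j)-a_j\bigr)\Bigr|
\le|\xi|(8B^2)^nh^2=\frac{L^2(8B^4)^n}{|\xi|}.$$
The terms of the sum are conditionally independent, and
$$|\zeta_j|\,\ell(g_j)\ge|\xi|B^{-n}h/L=1.$$
Thus Lemma~\ref{gap} applies to each of them. After removing the conditioning we obtain
\begin{equation}\label{main}
|\widehat\nu(\xi)|\le\gamma^{2^n}+\frac{L^2(8B^4)^n}{|\xi|}.
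\end{equation}

For large $|\xi|$, take the smallest $n$ with $\gamma^{2^n}\le1/|\xi|$. Then $2^n=O(\ln|\xi|)$, so $(8B^4)^n$ is bounded by a power of $\ln|\xi|$. In particular $h\le1$, and \eqref{main} is the required estimate. It implies $\|\nu\|_{1/4}<\infty$, so $\nu$ has a density in $L^2$ by Plancherel's theorem.
\end{proof}

\section{Absolute continuity}\label{ac}

Assume that $\PP(Z=1)<1$, and let $\mu$ be invariant for $(Z,\Phi)$ and not a point mass. Theorem~\ref{decay} does not apply to $\mu$ directly. The number of children may be unbounded, the derivatives of $\Phi$ may be arbitrarily small or large, and so on. We will show that it applies to a part of $\mu$.

Consider the ordered Galton--Watson tree whose vertices $v$ carry independent copies $(Z_v,\Phi_v)$ of $(Z,\Phi)$, where $Z_v$ is the number of children of $v$. Give the vertices of generation $n$ independent labels $X_v$ of law $\mu$, and compute the labels of the earlier generations by
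\begin{equation}\label{labels}
X_v=\Phi_v\Bigl(\sum_{w\text{ child of }v}X_w\Bigr).
\end{equation}
By invariance of $\mu$, these constructions are consistent as $n$ grows, so they define a labelling of the whole tree (cf.\ \cite{AB}). Given the pairs $(Z_v,\Phi_v)$ of the generations before $n$, the labelled subtrees rooted in generation $n$ are independent copies of the whole labelled tree.

Since $\E Z>1$, there is $k$ with $\E[Z;\,Z\le k]>1$. Call a vertex $v$ \emph{tame} if
$$Z_v\le k,\qquad\text{and}\qquad 1/K\le\Phi_v'\le K,\quad|\Phi_v''|\le K\quad\text{on }[0,k].$$
We fix $K>1$ so large that $\E[Z_v;\,v\text{ is tame}]>1$. Given $D\ge1$, call a vertex $w$ \emph{accessible} from $v$ if it is a descendant of $v$ lying $D$ generations below $v$, and all vertices on the path from $v$ to the parent of $w$ are tame.

The number $N_D$ of vertices accessible from the root is the size of the $D$-th generation of a supercritical Galton--Watson process. Thus $N_D\to\infty$ with a positive probability, which we denote by $8\theta_0$. Choose $M$ such that $M-1$ independent trials with success probability $\theta_0$ give at least two successes with probability at least $1/2$. Then fix $D$ such that $\PP(N_D\ge M)\ge4\theta_0$. Finally, fix $b\in(0,1)$ such that $\mu([b,1])\ge1/2$ and the restriction of $\mu$ to $[b,1]$ is not concentrated at one point.

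\begin{definition}\label{defgood}
Every vertex is \emph{$0$-good}. A vertex is \emph{$(n+1)$-good} if at least three vertices are accessible from it, the first of them has label at least $b$, and at least two of the others are $n$-good. A vertex is \emph{good} if it is $n$-good for all $n$.
\end{definition}

Whether a vertex is good depends only on its labelled subtree. By induction, an $(n+1)$-good vertex is $n$-good. Only finitely many vertices are accessible from a given one. Hence a vertex is good if and only if its first accessible vertex has label at least $b$ and at least two other accessible vertices are good.

\begin{lemma}\label{good}
The root is good with probability $\theta\ge\theta_0$. The law $\nu$ of its label, conditioned on this event, satisfies the assumptions of Theorem~\ref{decay} for some $c$ and $B$.
\end{lemma}

\begin{proof}
If the root is $n$-good with probability at least $\theta_0$, then by independence of the subtrees it is $(n+1)$-good with probability at least $4\theta_0\cdot\frac12\cdot\frac12=\theta_0$. This proves the first claim.

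Suppose that the root is good. Let $w$ be its first accessible vertex, and let $u_1,u_2$ be the first two good vertices among the other accessible ones. Condition on the following data:
\begin{enumerate}
\item the pairs $(Z_v,\Phi_v)$ of the generations before $D$;
\item which accessible vertices other than $w$ are good;
\item the labels of all vertices of generation $D$ except $u_1$ and $u_2$.
\end{enumerate}
These data determine that the root is good. About the subtrees of $u_1$ and $u_2$ they tell us only that $u_1$ and $u_2$ are good. Thus $X_{u_1}$ and $X_{u_2}$ are conditionally independent with law $\nu$. The label of the root is $F(X_{u_1},X_{u_2})$, where the function $F:[0,1]^2\to[0,1]$ is computed from the data by \eqref{labels}.

The function $F$ is concave and increasing, because it is built from sums and increasing concave functions. Its variables enter only along the paths from the root to $u_1$ and $u_2$. On these paths the vertices above generation $D$ are tame, so the arguments of $\Phi_v$ lie in $[0,k]$. Therefore $K^{-D}\le\partial_iF\le K^D$, and the second derivatives of $F$ are bounded in terms of $K$ and $D$. At a tame vertex we have $\Phi_v(x)\ge x/K$ on $[0,k]$. Applying this along the path to $w$, we get $F\ge bK^{-D}$. Hence $F\in\cF$ for $c=bK^{-D}$ and a suitable nonrandom $B$, and $\nu$ is carried by $[c,1]$.

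Now condition instead on (1), (2) and all labels of generation $D$ except $X_w$. Given that the root is good, the law of $X_w$ is the normalized restriction of $\mu$ to $[b,1]$. The label of the root is a strictly increasing function of $X_w$. Thus $\nu$ is not a point mass.
\end{proof}

The next theorem is Theorem~E.

\begin{theorem}\label{abscont}
The measure $\mu$ is absolutely continuous.
\end{theorem}

\begin{proof}
Let $\mu_{\rm s}$ be the singular part of $\mu$ and let $\sigma$ be its total mass. We have $\mu\ge\theta\nu$, and $\nu$ is absolutely continuous by Lemma~\ref{good} and Theorem~\ref{decay}. Hence $\sigma<1$.

Invariance means that $\mu=\E\,\Phi_*(\mu^{*Z})$. A convolution with one absolutely continuous factor is absolutely continuous, and $\Phi_*$ preserves absolute continuity because $\Phi'>0$. Therefore $\E\,\Phi_*(\mu^{*Z}-\mu_{\rm s}^{*Z})$ is an absolutely continuous part of $\mu$. Its mass is $1-\E\,\sigma^Z$, so $\sigma\le\E\,\sigma^Z$. Since $Z\ge1$ and $\PP(Z\ge2)>0$, we have $\E\,t^Z<t$ for $0<t<1$. Thus $\sigma=0$.
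\end{proof}

\begin{proof}[Proof of Theorem~B]
Condition the original tree on being infinite, and let $Z\ge1$ be the number of children of the root whose subtrees are infinite. Given $Z$, these subtrees are independent copies of the conditioned tree, and the other subtrees contribute nothing to \eqref{rec}. By Theorem~A, the measure $\mu_\lambda$ is carried by $(0,1]$. Thus it is invariant for $(Z,\phi)$, where
$$\phi(x)=\frac{x}{\lambda+x}.$$
We have $\PP(Z=1)=\sum kp_kq^{k-1}=f'(q)<1$. If $q=0$, then $Z$ has law $(p_k)$, and if $q>0$, then $f'(q)>0$. In both cases $Z$ is not constant. Hence $\phi(Zx)$ is not constant for any $x>0$, so $\mu_\lambda$ is not a point mass. Now Theorem~\ref{abscont} applies.
\end{proof}

We give one application in which the maps are not M\"obius.

\begin{corollary}
Consider the Ising model with coupling $J>0$, no external field and plus boundary conditions at infinity, on the Galton--Watson tree conditioned on being infinite. If $m\tanh J>1$, then the magnetization at the root has an absolutely continuous law.
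\end{corollary}

\begin{proof}
Write the magnetization at $v$, for the model on the subtree of $v$, as $\tanh h_v$. Then $h_v$ is the sum of $\artanh(\tanh J\tanh h_w)$ over the children $w$ of $v$. It vanishes if the subtree is finite, and when $m\tanh J>1$ it is almost surely positive otherwise (see \cite{L89}, \cite{PP}). Thus the conditional law of $J^{-1}\artanh(\tanh J\tanh h_v)$ is invariant for $(Z,\Phi)$, where $Z$ is as above and
$$\Phi(x)=J^{-1}\artanh(\tanh J\tanh Jx).$$
The derivative $\Phi'(x)=\tanh J/(1+\sinh^2Jx/\cosh^2J)$ is positive and decreasing. We conclude as in the proof of Theorem~B.
\end{proof}

\section{Smoothness of the density}\label{smooth}

In this section $\mu=\mu_\lambda$, and $Z$ and $\phi$ are as in the proof of Theorem~B. The variable $Z$ is a binomial thinning of the original number of children, conditioned on being positive. Hence it has finite moments of all orders if and only if $(p_k)$ does. Write
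$$\pi_k=\PP(Z=k),\qquad\Lambda=\max(\lambda,1/\lambda),\qquad x_*=\max(0,1-\lambda).$$
For $t>0$, the inequality $\pi_1\Lambda^t<1$ is equivalent to $t<\kappa$. The point $x_*$ is fixed by $\phi$, and it is the value of $\beta$ for the tree consisting of a single ray. Since adding edges does not decrease the conductance, $\mu$ is carried by $[x_*,1]$.

We will show that convolution with $\mu$ improves Sobolev regularity by a fixed amount. First we estimate what is lost under $\phi$ and its iterates $\phi^j$. We use the notation $s^+=\max(s,0)$.

\begin{lemma}\label{push}
For every $s\ge-1$ there are constants $C,A$ such that for all $k\ge1$, $j\ge0$ and all finite measures $\rho$:
\begin{enumerate}
\item if $\rho$ is carried by $[0,k]$, then $\|\phi_*\rho\|_s\le Ck^A\|\rho\|_s$;
\item if $\rho$ is carried by $[x_*,1]$, then
$$\|(\phi^j)_*\rho\|_s\le C(j+1)^A\Lambda^{j(s^++1/2)}\|\rho\|_s.$$
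\end{enumerate}
\end{lemma}

\begin{proof}
Fix an integer $r\ge\max(s,1)$. Let $\psi$ be an increasing diffeomorphism of $\R$ such that $1/\psi'$ and $|\psi'|,\dots,|\psi^{(r+1)}|$ are bounded by $Q\ge1$. Then the norm of $\psi_*$ on $H^s$ is bounded by a polynomial in $Q$. Indeed, on $H^r$ this follows from the chain rule, and on $H^{-1}$ from duality with the operator $u\mapsto u\circ\psi$ on $H^1$. The other values of $s$ follow by interpolation.

Suppose that $\psi$ satisfies these bounds only on the $t$-neighborhood of an interval carrying $\rho$, where $t\le1$. Then we replace $\psi'$ by $\chi\psi'+1-\chi$, where $\chi$ is a cutoff function equal to $1$ on this interval. This does not change $\psi_*\rho$ and gives a bound polynomial in $Q/t$. For $\psi=\phi$ on $[0,k]$ we can take $t=\min(1,\lambda/2)$ and $Q=O(k^2)$. This proves (1).

For (2), set $S_j=1+\lambda+\dots+\lambda^{j-1}$, so that $\phi^j(x)=x/(\lambda^j+S_jx)$. The derivative of $\psi=\Lambda^j\phi^j$ is $1/d_j(x)^2$, where
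$$d_j(x)=\begin{cases}1+\lambda^{-j}S_jx&\text{if }\lambda\ge1,\\
\lambda^j+S_jx&\text{if }\lambda<1.\end{cases}$$
In both cases $d_j$ is affine, $d_j(x_*)=1$, and its slope lies in $[0,j]$. Hence we can take $t=1/(2j+2)$ and $Q$ polynomial in $j$. It remains to compose $\psi$ with $x\mapsto\Lambda^{-j}x$. A change of variable in the definition of $\|\cdot\|_s$ shows that this dilation multiplies the norm by at most $\Lambda^{j(s^++1/2)}$.
\end{proof}

The next lemma can also be deduced from \cite{Li}. We derive it from the results of Section~\ref{ac}.

\begin{lemma}\label{power}
If $\E Z<\infty$, then there are $C,\delta>0$ such that $|\widehat\mu(\xi)|\le C(1+|\xi|)^{-\delta}$ for all $\xi$.
\end{lemma}

\begin{proof}
In the labelled tree for $(Z,\phi)$, let $v_0$ be the root, let $v_{i+1}$ be the first child of $v_i$, and write $Z_i=Z_{v_i}$. Call the index $i$ \emph{useful} if $v_i$ has a second child and this child is good. The pairs formed by $Z_i$ and the indicator that $i$ is useful are independent and identically distributed, and $i$ is useful with probability $(1-\pi_1)\theta>0$. Let $n$ be the first useful index and let $w$ be the second child of $v_n$.

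Condition on $n$, on $Z_0,\dots,Z_n$, and on the labels of all children of $v_0,\dots,v_n$ other than $v_1,\dots,v_n$ and $w$. Then $X_w$ has the law $\nu$ from Lemma~\ref{good}. The conditional law $\rho$ of the label of the root is obtained from $\nu$ in $n+1$ steps. The step at $v_i$ is a translation, which gives a measure on $[0,Z_i]$, followed by $\phi_*$. By Theorem~\ref{decay} and Lemma~\ref{push}(1),
$$\|\rho\|_{1/4}\le R,\qquad\text{where}\quad R=\|\nu\|_{1/4}\prod_{i=0}^nCZ_i^A.$$
By dominated convergence, $\E[(CZ_0^A)^\eps;\,0\text{ is not useful}]<1$ for some $\eps\in(0,1)$ with $A\eps\le1$. Summing a geometric series over the values of $n$, we get $\E R^\eps<\infty$.

Let $\chi$ be a smooth compactly supported function equal to $1$ on $[0,1]$. The function $\chi(x)e^{i\xi x}$ has norm $O(|\xi|^{-1/4})$ in $H^{-1/4}$. Pairing it with $\rho$, we get $|\widehat\rho(\xi)|\le C'R|\xi|^{-1/4}$. Since also $|\widehat\rho|\le1$,
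$$|\widehat\mu(\xi)|\le\E\min\bigl(1,C'R|\xi|^{-1/4}\bigr)\le\E\bigl[(C'R)^\eps\bigr]\,|\xi|^{-\eps/4}.\qedhere$$
\end{proof}

\begin{theorem}\label{sobolev}
If all moments of $Z$ are finite and $0\le s<\kappa-1/2$, then $\mu\in H^s$.
\end{theorem}

\begin{proof}
Splitting according to the first vertex with at least two children, we get
\begin{equation}\label{series}
\mu=\sum_{j\ge0}\sum_{k\ge2}\pi_1^j\pi_k\,(\phi^j)_*\phi_*(\mu^{*k}).
\end{equation}
Here $\mu^{*k}$ is carried by $[0,k]$, and $\phi_*(\mu^{*k})$ by $[x_*,1]$.

Every probability measure belongs to $H^{-1}$. Suppose that $\mu\in H^t$ for some $t\in[-1,s)$, and set $u=\min(t+\delta,s)$. For $k\ge2$, Lemma~\ref{power} gives $|\widehat\mu(\xi)|^k\le C(1+|\xi|)^{-\delta}|\widehat\mu(\xi)|$. Thus $\|\mu^{*k}\|_u\le C\|\mu\|_t$, with $C$ independent of $k$. By \eqref{series} and Lemma~\ref{push}, and since $u^+\le s$,
$$\|\mu\|_u\le C'\|\mu\|_t\sum_{j\ge0}(j+1)^A\bigl(\pi_1\Lambda^{s+1/2}\bigr)^j\sum_{k\ge2}\pi_kk^A.$$
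Both sums converge by our assumptions, so $\mu\in H^u$. After finitely many such steps we reach $u=s$.
\end{proof}

\begin{proof}[Proof of Theorem~D]
If $0\le r<\kappa-1$, choose $s$ with $r+1/2<s<\kappa-1/2$. Then $\mu\in H^s\subset C^r$, by Theorem~\ref{sobolev} and the Sobolev embedding theorem.

Assume now that $\kappa<\infty$. With probability $\pi_1^j$, each of the first $j$ vertices of the labelled tree has one child. The label of the root then lies in $\phi^j([x_*,1])$. The formula for $d_j$ shows that $(\phi^j)'\le\Lambda^{-j}$ on $[x_*,1]$. Hence
\begin{equation}\label{lower}
\mu\bigl([x_*,x_*+\Lambda^{-j}]\bigr)\ge\pi_1^j=\Lambda^{-j\kappa}.
\end{equation}
The density vanishes to the left of $x_*$. If it is of class $C^r$, then the left-hand side of \eqref{lower} is $O(\Lambda^{-j(r+1)})$, so $r\le\kappa-1$. In the same way, if the density is bounded, then $\kappa\ge1$.
\end{proof}

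\begin{proof}[Proof of Theorem~C]
For $\lambda=1$ we have $\kappa=\infty$. Thus, if all moments are finite, the density is of class $C^\infty$ by Theorem~D.

Conversely, let the density be of class $C^\infty$. It vanishes to the right of $1$, so $\mu([1-t,1])=O(t^N)$ as $t\to0$, for every $N$. Let $a>0$ be the mean of $\mu$, and let the $X_i$ be as in \eqref{rde}. The average of $X_1,\dots,X_k$ lies in $[0,1]$ and has mean $a$, so it is at least $a/2$ with probability at least $a/2$. Since $1-\phi(x)\le1/x$, this gives
$$\frac a2\,\PP(Z\ge k)\le\mu\Bigl(\Bigl[1-\frac2{ak},1\Bigr]\Bigr)=O(k^{-N})$$
for every $N$. Therefore all moments of $Z$, and hence of $(p_k)$, are finite.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aid} E. A\"{\i}d\'ekon, \emph{Speed of the biased random walk on a Galton--Watson tree}, Probab. Theory Related Fields \textbf{159} (2014), 597--617.

\bibitem{AB} D. Aldous and A. Bandyopadhyay, \emph{A survey of max-type recursive distributional equations}, Ann. Appl. Probab. \textbf{15} (2005), 1047--1110.

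\bibitem{BMS} V. Bergelson, M. Misiurewicz and S. Senti, \emph{Affine actions of a free semigroup on the real line}, Ergodic Theory Dynam. Systems \textbf{26} (2006), 1285--1305.

\bibitem{CL} N. Curien and J.-F. Le Gall, \emph{The harmonic measure of balls in random trees}, Ann. Probab. \textbf{45} (2017), 147--209.

\bibitem{KK} S. Kittle and C. Kogler, \emph{On absolute continuity of inhomogeneous and contracting on average self-similar measures}, preprint, 2024.

\bibitem{Li} J. Li, \emph{Fourier decay, renewal theorem and spectral gaps for random walks on split semisimple Lie groups}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{55} (2022), 1613--1653.

\bibitem{Liu} Q. Liu, \emph{Asymptotic properties and absolute continuity of laws stable by random weighted mean}, Stochastic Process. Appl. \textbf{95} (2001), 83--107.

\bibitem{L89} R. Lyons, \emph{The Ising model and percolation on trees and tree-like graphs}, Comm. Math. Phys. \textbf{125} (1989), 337--353.

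\bibitem{L90} R. Lyons, \emph{Random walks and percolation on trees}, Ann. Probab. \textbf{18} (1990), 931--958.

\bibitem{L00} R. Lyons, \emph{Singularity of some random continued fractions}, J. Theoret. Probab. \textbf{13} (2000), 535--545.

\bibitem{LPP95} R. Lyons, R. Pemantle and Y. Peres, \emph{Ergodic theory on Galton--Watson trees: speed of random walk and dimension of harmonic measure}, Ergodic Theory Dynam. Systems \textbf{15} (1995), 593--619.

\bibitem{LPP97} R. Lyons, R. Pemantle and Y. Peres, \emph{Unsolved problems concerning random walks on trees}, in: Classical and Modern Branching Processes, IMA Vol. Math. Appl. \textbf{84}, Springer, New York, 1997, 223--237.

\bibitem{LP} R. Lyons and Y. Peres, \emph{Probability on Trees and Networks}, Cambridge University Press, New York, 2016.

\bibitem{PD} A. G. Pakes and F. M. Dekking, \emph{On family trees and subtrees of simple branching processes}, J. Theoret. Probab. \textbf{4} (1991), 353--369.

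\bibitem{PP} R. Pemantle and Y. Peres, \emph{The critical Ising model on trees, concave recursions and nonlinear capacity}, Ann. Probab. \textbf{38} (2010), 184--206.

\bibitem{SSU} K. Simon, B. Solomyak and M. Urba\'nski, \emph{Invariant measures for parabolic IFS with overlaps and random continued fractions}, Trans. Amer. Math. Soc. \textbf{353} (2001), 5145--5164.

\end{thebibliography}

\end{document}
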